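\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}

\title{Szemer\'edi's theorem with random differences \\ below the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  For every $k \ge 3$ and $\delta > 0$ we find $c > 0$ with the following
  property. If $p \ge n^{-1/2-c}$, then with high probability a $p$-random
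  subset of $[n]$ contains, for each $S \subset [n]$ of size at least
  $\delta n$, the common difference of a $k$-term arithmetic progression in $S$.
  In particular, about $\sqrt n$ random differences suffice for every fixed
  length. The earlier bounds were $p \ge n^{-2/k+o(1)}$, by Bri\"et, Dvir and
  Gopi and by Bri\"et and Castro-Silva, and
  $p \ge n^{-\Omega(1/\log\log k)}$, by Dahia. Ours is stronger for every
  $k \ge 4$. The proof constructs a small cover for the approximate maximisers
  of signed counts of progressions, using a fixed point equation.
\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's theorem~\cite{Sz} says that, for fixed $k$ and $\delta > 0$ and
large $n$, any $\delta n$ elements of $[n]$ include a $k$-term arithmetic
progression, or $k$-AP. The common difference can be required to lie in a much
smaller set than $[n]$: by the theorem of Bergelson and Leibman~\cite{BL}, for
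example, it can be taken to be a square. Szemer\'edi's theorem with random
differences asks how small $p$ can be if the difference has to lie in $[n]_p$,
the random set containing each element of $[n]$ independently with
probability~$p$.

Christ~\cite{Ch} and Frantzikinakis, Lesigne and Wierdl~\cite{FLW12, FLW16}
showed that $p$ can be a small negative power of $n$. Methods from the theory of
locally decodable codes brought this down to $p \ge n^{-2/k+o(1)}$, in work of
Bri\"et, Dvir and Gopi~\cite{BDG} (see also~\cite{BG}) for even $k$ and of
Bri\"et and Castro-Silva~\cite{BC} for odd $k$. Recently, Dahia~\cite{Da} used a
construction of Green and Ruzsa~\cite{GR} for the arithmetic Kakeya problem to
reach $p \ge n^{-\Omega(1/\log\log k)}$. In all of these results the exponent
tends to zero as $k$ grows. The conjecture of~\cite{FLW16}, by contrast, is that
$pn/\log n \to \infty$ is enough for every $k$. (Its analogue in vector spaces
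over finite fields is false; see~\cite{Al, AT}.)

We obtain an exponent larger than $1/2$ for all $k$. As in~\cite{Da}, write
$\cD_k(S)$ for the set of positive integers that occur as the common difference
of a $k$-AP in $S$.

\begin{thm}
  \label{thm:main}
  For all $k \ge 3$ and $\delta > 0$ there is $c = c(k,\delta) > 0$ such that,
  whenever $p \ge n^{-1/2-c}$,
  \[
    \PP\big(\cD_k(S) \cap [n]_p \ne \emptyset \text{ for every } S \subset [n]
    \text{ with } |S| \ge \delta n\big) \to 1
    \qquad \text{as } n \to \infty.
  \]
\end{thm}

This improves the known bounds by a power of $n$ for each fixed $k \ge 4$ and
$\delta > 0$. It does not improve the bound $n^{-2/3+o(1)}$ for $k = 3$. Although
$c$ is small and depends on $k$ and $\delta$, the single choice $p = n^{-1/2}$
works for all of them. It follows, for instance, that if each $d \in \NN$ is
selected independently with probability $d^{-1/2}$, then almost surely every set
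of positive upper density contains progressions of every length with a selected
difference.

The closest earlier work is~\cite{Da}, from which we take the plan of a union
bound over a \emph{small cover}, a notion that comes from the work of Alon and
Pham~\cite{AP} on random Cayley graphs. Dahia's cover consists of subsets of
translates of a set $Y$ with $[n] \subset \cD_k(Y)$. As he observes, such a set
has at least $\sqrt n$ elements, so that argument cannot go below
$p = n^{-1/2}$. Under the arithmetic Kakeya conjecture, the exponent it gives
must even tend to zero with $k$.

Our cover consists of functions and does not use Kakeya sets. Following the
symmetrisation arguments of~\cite{BDG, BG, BC}, we attach signs to the
differences. We then cover, for each choice of signs, only one function which
nearly maximises the signed count of progressions. For a finite abelian group
$\Gamma$, let $\cK(\Gamma)$ be the set of functions
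$f = (f_1,\dots,f_k) \colon \Gamma \to [-1,1]^k$, and for $d \in \Gamma$ put
\[
  \Lambda_d(f) = \EE_{x \in \Gamma} \prod_{j=1}^k f_j(x + jd).
\]

\begin{lemma}
  \label{lem:cover}
  For all $k \ge 3$ and $\eta \in (0,1)$ there is $c \in (0,1/20)$ such that,
  for every sufficiently large prime $N$, some family $\cF \subset \cK(\ZZ_N)$
  satisfies the following.
  \begin{enumerate}[(a)]
    \item $|\cF| \le \exp(N^{1/2-2c})$.
    \item Let $p = N^{-1/2-c}$ and let $D$ be a $p$-random subset of $\ZZ_N$.
      With probability $1 - o(1)$ as $N \to \infty$, every
      $\eps \in \{-1,1\}^D$ satisfies
      \[
        \max_{f \in \cF} \sum_{d \in D} \eps_d \Lambda_d(f)
        \ge \max_{f \in \cK(\ZZ_N)} \sum_{d \in D} \eps_d \Lambda_d(f)
        - \eta p N.
      \]
  \end{enumerate}
\end{lemma}

To deduce the theorem we need Varnavides's form of Szemer\'edi's theorem
(\cite{Va}, see~\cite[Theorem 9.3.1]{Zh}): there is
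$\gamma = \gamma(k,\delta) \in (0,1)$ such that, for large $n$, every
$S \subset [n]$ with $|S| \ge \delta n$ contains at least $\gamma n^2$ $k$-APs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Choose a prime $N$ with $2n < N \le 4n$. Take $c$ and $\cF$ from
  Lemma~\ref{lem:cover} with $\eta = \gamma/200$, and put $p_0 = N^{-1/2-c}$.
  Let $D$ be a $p_0$-random subset of $\ZZ_N$ with independent uniform signs
  $\eps_d$. With high probability $|D| \le 2p_0N$. Given such a $D$, Hoeffding's
  inequality shows that the probability that some $f \in \cF$ has
  $\sum_d \eps_d\Lambda_d(f) \ge \eta p_0 N$ is at most
  \[
    \exp\big(N^{1/2-2c} - \eta^2 N^{1/2-c}/4\big) = o(1).
  \]
  By Lemma~\ref{lem:cover}(b), therefore, with high probability
  \begin{equation}
    \label{eq:signed}
    \sum_{d \in D} \eps_d \Lambda_d(f) < 2\eta p_0 N
    \qquad \text{for all } f \in \cK(\ZZ_N).
  \end{equation}

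  Split $D = D^+ \cup D^-$ according to sign, and let $D^*$ be the set of
  $d \in [n]$ such that $d$ or $-d$ belongs to $D^-$. This is a binomial random
  subset of $[n]$ with density at most $p_0 \le p$. Also, $0 \notin D^-$ with
  high probability. By monotonicity, it is enough to prove that the following
  event $E$ has probability $o(1)$: we have $0 \notin D^-$, and
  $\cD_k(S) \cap D^* = \emptyset$ for some $S \subset [n]$ with
  $|S| \ge \delta n$.

  Condition on a value of $D^-$ for which $E$ holds, fix such an $S$, and put
  $f = (1_S,\dots,1_S)$. As $N > 2n$, a progression modulo $N$ inside $[n]$ is
  a progression of integers. Hence $\Lambda_d(f) = 0$ for $d \in D^-$, while
  $\sum_{d \in \ZZ_N} \Lambda_d(f) \ge \gamma N/16$. Each $d \notin D^-$ lies in
  $D^+$ independently with probability at least $p_0/2$. The left side of
  \eqref{eq:signed} is thus a sum of independent $[0,1]$-valued variables whose
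  mean is at least $\gamma p_0N/32 \ge 6\eta p_0N$. By Chernoff's inequality,
  \eqref{eq:signed} fails with conditional probability at least $1/2$. It
  follows that $\PP(E) = o(1)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:cover}}

We first describe the argument. After subtracting a small quadratic penalty from
the signed count, a maximiser satisfies a fixed point equation. This expresses
its value at a point through an average over the progressions containing that
point. The average can be estimated from a small sample of $D$, so the equation
remains approximately true inside a random two-dimensional progression whose
size is slightly larger than $1/p$. On this small progression, we describe the
solution with polynomially fewer bits than there are points. We then repeatedly
enlarge the progression by a constant factor, at a cost of $O(1)$ bits each time.

Several of the ingredients have precedents. The equation is analogous to the
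mean-field equations studied by Eldan and Gross~\cite{EG}. Subsampling is used
to shorten descriptions in the work of Katz and Trevisan~\cite{KT} on locally
decodable codes and in that of Conlon and Gowers~\cite{CG} on sparse random
sets.

For a vector-valued function $u$ on a finite abelian group $\Gamma$, write
$\|u\|^2 = \EE_x |u(x)|^2$, where $|\cdot|$ is the Euclidean norm, and let
$\langle\cdot,\cdot\rangle$ be the corresponding inner product. A
\emph{$\tau$-net} for a set of functions is a family containing a function
within distance $\tau$ of each member of the set. Products of $\RR^k$-valued
functions are taken coordinatewise. We also apply the $1$-Lipschitz map
$\cl(t) = \max\{-1,\min\{1,t\}\}$ coordinatewise. For $v \in \Gamma$ and
$g \in \cK(\Gamma)$, define $P_vg \in \cK(\Gamma)$ by
\[
  (P_v g)_i(x) = \prod_{j \ne i} g_j\big(x + (j-i)v\big).
\]
A \emph{$\xi$-system} consists of a group $\Gamma = \ZZ_q^2$, where
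$q \ge 1/\xi$ is prime, a non-empty set $V \subset \Gamma$ satisfying
\begin{equation}
  \label{eq:uniform}
  |\EE_{v \in V}\, \chi(v)| \le \xi
  \qquad \text{for every non-trivial character $\chi$ of $\Gamma$,}
\end{equation}
and arbitrary signs $(\eps_v)_{v \in V}$. Its \emph{operator} is the non-linear
map $Pg = \EE_{v \in V}\, \eps_v P_v g$.

The next two lemmas are the main inputs, and are proved in
Sections~\ref{sec:extend} and~\ref{sec:compress}. The first prevents errors from
accumulating as the progression grows.

\begin{lemma}
  \label{lem:extend}
  There is $C = C(k) \ge 1$ with the following property. Let $\tau \in (0,1)$,
  and let $\xi$ be sufficiently small in terms of $k$ and $\tau$. For every
  $\xi$-system and every $h \in \cK(\Gamma)$, the set
  $\{Pg : g \in \cK(\Gamma),\ \|g - h\| \le \tau\}$ has a $C\tau^2$-net of size
  $O_{k,\tau}(1)$.
\end{lemma}

The second is what takes the exponent past $1/2$. It is important that $c_0$
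does not depend on the density of $V$.

\begin{lemma}
  \label{lem:compress}
  For all $k \ge 3$, $K \ge 1$ and $\tau \in (0,1)$ there is $c_0 \in (0,1/3]$
  such that the following holds when $\xi$ is sufficiently small in terms of
  $k$, $K$ and $\tau$. For every $\xi$-system and every
  $w \colon \Gamma \to [0,K]^k$, the set of $g \in \cK(\Gamma)$ with
  \begin{equation}
    \label{eq:fixed}
    \|g - \cl(w\,Pg)\| \le \xi
  \end{equation}
  has a $\tau$-net in $\cK(\Gamma)$ of size at most $\exp(|\Gamma|^{1-c_0})$.
\end{lemma}

We need two elementary facts as well. A point outside a box cannot be a middle
term of a progression whose other terms lie in the box. We get around this by
giving each position its own box, with strictly convex radii. For $i \in [k]$,
set
\[
  \square_i(L) = \big\{x \in \ZZ^2 : |x|_\infty \le (k^2 + i^2)L\big\}
  \qquad \text{and} \qquad \rho = \frac{1}{4k^2}.
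\]

\begin{lemma}
  \label{lem:boxes}
  Let $L \ge k$, $i \in [k]$ and $x \in \square_i((1+\rho)L)$. At least
  $\rho L^2$ vectors $v \in \ZZ^2$ satisfy $x + (j-i)v \in \square_j(L)$ for all
  $j \in [k] \setminus \{i\}$.
\end{lemma}

\begin{proof}
  Put $r_j = k^2 + j^2$ and write $x = r_i y$, where $y \in \RR^2$ and
  $|y|_\infty \le (1+\rho)L$. There are at least
  $\lfloor L/k \rfloor^2 \ge \rho L^2$ integer vectors $v = 2iy + z$ with
  $|z|_\infty \le L/(2k)$. For each of them,
  \[
    x + (j-i)v = \big(r_j - (j-i)^2\big)y + (j-i)z.
  \]
  If $j \ne i$, this has sup norm at most $(r_j - 1)(1+\rho)L + L/2 \le r_jL$.
\end{proof}

The other fact lets us assemble a function from its approximations on translates
of a set.

\begin{lemma}
  \label{lem:patch}
  Let $Z$ be a non-empty subset of a finite abelian group $\Gamma$, and let
  $f \in \cK(\Gamma)$, $h \colon \Gamma \times Z \to [-1,1]^k$ and $s \in \NN$.
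  Given $x_1,\dots,x_s \in \Gamma$, put $\tilde f(y) = h(x_l, y - x_l)$ for the
  least $l$ with $y - x_l \in Z$, and $\tilde f(y) = 0$ if there is no such $l$.
  For some choice of $x_1,\dots,x_s$,
  \[
    \|\tilde f - f\|^2 \le \EE_{x \in \Gamma,\, z \in Z}\,
    |h(x,z) - f(x+z)|^2 + k e^{-s|Z|/|\Gamma|}.
  \]
\end{lemma}

\begin{proof}
  Choose the $x_l$ independently and uniformly, and fix $y$. The probability
  that no $y - x_l$ lies in $Z$ is at most $e^{-s|Z|/|\Gamma|}$. Conditionally
  on the opposite event, the first one that does is uniform in $Z$. Averaging
  over $y$ gives the bound in expectation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
  With $C$ as in Lemma~\ref{lem:extend}, put
  \[
    \kappa = \frac{\eta}{k}, \qquad K = \frac{(40k^3)^2}{\kappa\rho}, \qquad
    \tau = \min\Big\{\frac{1}{2KC}, \frac{\eta}{200k^4}\Big\}.
  \]
  Take $c_0$ from Lemma~\ref{lem:compress}, fix $\xi \le \tau/2$ small enough
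  for Lemmas~\ref{lem:extend} and~\ref{lem:compress}, and let $c = c_0/14$.
  Implied constants in this proof depend only on $k$ and $\eta$. Define
  \[
    p_1 = N^{-1/2-3c} \qquad \text{and} \qquad L_t = (1+\rho)^t N^{1/4+2c}
    \quad (t \ge 0),
  \]
  so that $p_1L_t^2 \ge N^c$. Let $T = O(\log N)$ be the least integer with
  $L_T \ge \sqrt N/\log N$.

  Let $q_t$ be the least prime that is at least $20k^3L_t$. Then
  $q_t \le 40k^3L_t$, and $q_T^2 = O(N/\log^2 N)$. We identify
  $\Gamma_t = \ZZ_{q_t}^2$ with the set $\{x \in \ZZ^2 : |x|_\infty < q_t/2\}$,
  which contains all the boxes $\square_i(L_{t+1})$. For
  $x \in \square_i(L_{t+1})$, let
  \[
    W_{t,i}(x) = \big\{v \in \ZZ^2 : x + (j-i)v \in \square_j(L_t)
    \text{ for all } j \ne i\big\}.
  \]
  Let the $i$-th coordinate of $w_t \colon \Gamma_t \to \RR^k$ equal
  $q_t^2/(\kappa|W_{t,i}(x)|)$ at $x \in \square_i(L_{t+1})$, and zero
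  elsewhere. By Lemma~\ref{lem:boxes}, $w_t$ takes values in $[0,K]^k$.

  For $F \colon \ZZ^2 \to [-1,1]^k$, let $F^{(t)}$ have coordinates
  $F_i 1_{\square_i(L_t)}$. We can regard both $F^{(t)}$ and $F^{(t+1)}$ as
  members of $\cK(\Gamma_t)$. For $x \in \square_i(L_{t+1})$ and
  $v \in \Gamma_t$, we have
  \begin{equation}
    \label{eq:nowrap}
    (P_vF^{(t)})_i(x) = 1_{W_{t,i}(x)}(v) \prod_{j \ne i} F_j\big(x + (j-i)v\big),
  \end{equation}
  where the left side is computed in $\Gamma_t$ and the right side in $\ZZ^2$.
  Indeed, all the boxes involved have radius at most $3k^2L_t$. If either side
  is non-zero, then a factor with $|j - i| = 1$ shows that
  $|v|_\infty \le 6k^2L_t$. Hence $|x + (j-i)v|_\infty < q_t/2$ for all $j$, and
  no reduction modulo $q_t$ occurs. The same bound on $v$ shows that
  $W_{t,i}(x) \subset \Gamma_t$.

  \medskip
  \noindent\emph{Step 1: the family.}
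  Given $D' \subset \ZZ_N$ and a homomorphism $\phi \colon \ZZ^2 \to \ZZ_N$, put
  $V_t = \Gamma_t \cap \phi^{-1}(D')$. Call $(D',\phi)$ \emph{regular} if
  $|D'| \le 2p_1N$, the map $\phi$ is injective on $\Gamma_T$, and for all
  $t \le T$ the set $V_t$ satisfies \eqref{eq:uniform} in $\Gamma_t$ and
  \begin{equation}
    \label{eq:sizeV}
    \big||V_t| - p_1q_t^2\big| \le N^{-c/4}p_1q_t^2.
  \end{equation}
  Fix a regular pair and signs on $D'$. Giving $v \in V_t$ the sign of $\phi(v)$
  defines a $\xi$-system on $\Gamma_t$, whose operator we denote by $P^{(t)}$.
  Call $F \colon \ZZ^2 \to [-1,1]^k$ \emph{admissible} if, in the norm of
  $\Gamma_t$,
  \begin{equation}
    \label{eq:admissible}
    \big\|F^{(t+1)} - \cl\big(w_t\,P^{(t)}F^{(t)}\big)\big\| \le \xi
    \qquad \text{for all } 0 \le t < T.
  \end{equation}

  We claim that, for each $t \le T$, the functions $F^{(t)}$ with $F$ admissible
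  have a $\tau$-net $\cN_t \subset \cK(\Gamma_t)$ with
  $\log|\cN_t| \le |\Gamma_0|^{1-c_0} + O(t)$. For $t = 0$, restrict the $i$-th
  coordinate in \eqref{eq:admissible} to $\square_i(L_0)$. This shows that
  $F^{(0)}$ satisfies \eqref{eq:fixed}, with $w_0$ restricted in the same way,
  so Lemma~\ref{lem:compress} applies.

  Given $\cN_t$, apply Lemma~\ref{lem:extend} to each of its members. We obtain
  a list of $O(|\cN_t|)$ functions $y$ such that, for every admissible $F$, one
  of them is within $C\tau^2$ of $P^{(t)}F^{(t)}$. For that $y$,
  \[
    \|F^{(t+1)} - \cl(w_ty)\| \le \xi + KC\tau^2 \le \tau.
  \]
  Extending by zero from $\Gamma_t$ to $\Gamma_{t+1}$ does not increase norms,
  so we can let $\cN_{t+1}$ consist of the functions $\cl(w_ty)$. This proves
  the claim. As $(1/2+4c)(1-14c) \le 1/2 - 3c$, we have
  $\log|\cN_T| = O(N^{1/2-3c})$.

  Let $s = \lceil \log^3 N \rceil$. Given $x_1,\dots,x_s \in \ZZ_N$ and
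  $h_1,\dots,h_s \in \cN_T$, define $\tilde f \in \cK(\ZZ_N)$ as follows. If $l$
  is least such that $y = x_l + \phi(z)$ for some $z \in \square_1(L_T)$, then
  $\tilde f(y) = h_l(z)$. If there is no such $l$, then $\tilde f(y) = 0$. Let
  $\cF$ consist of all these functions, over all regular pairs and all signs on
  $D'$. There are at most $(2N+1)^{2p_1N}$ signed sets $D'$ and $N^2$
  homomorphisms, so
  \[
    \log|\cF| \le O(p_1N\log N) + s\big(\log N + \log|\cN_T|\big)
    = O\big(N^{1/2-3c}\log^3 N\big).
  \]
  This proves (a).

  \medskip
  \noindent\emph{Step 2: the event for $D$.}
  Form $D'$ by keeping each element of $D$ independently with probability
  $p_1/p$, and choose $\phi$ uniformly and independently. The probability that
  $\phi$ is not injective on $\Gamma_T$ is at most $4q_T^2/N = o(1)$. For a
  fixed $\phi$ that is injective there, $V_t$ is a $p_1$-random subset of
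  $\Gamma_t$. By Bernstein's inequality, for each character $\chi$ of
  $\Gamma_t$,
  \[
    \Big|\sum_{v \in V_t}\chi(v) - p_1\sum_{v \in \Gamma_t}\chi(v)\Big|
    \le N^{-c/4}p_1q_t^2
  \]
  except with probability $\exp(-\Omega(N^{c/2}))$. A union bound over $t$ and
  $\chi$, together with Chernoff's inequality for $|D'|$, shows that $(D',\phi)$
  is regular with probability $1 - o(1)$. By Markov's inequality, with high
  probability $D$ satisfies
  \begin{equation}
    \label{eq:typical}
    0 \notin D, \qquad |D| \le 2pN, \qquad
    \PP\big((D',\phi) \text{ is regular} \mid D\big) \ge 1/2.
  \end{equation}
  From now on we fix such a $D$ and an arbitrary $\eps \in \{-1,1\}^D$.

  \medskip
  \noindent\emph{Step 3: the fixed point equation.}
  Write $\Lambda = (pN)^{-1}\sum_{d \in D}\eps_d\Lambda_d$, and let $f$ maximise
  $\Lambda(f) - \kappa\|f\|^2/2$ over $\cK(\ZZ_N)$. The penalty lies between $0$
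  and $\kappa k/2$, so
  \begin{equation}
    \label{eq:nearmax}
    \Lambda(f) \ge \max_{\cK(\ZZ_N)} \Lambda - \eta/2.
  \end{equation}
  Put $G = (pN)^{-1}\sum_{d \in D}\eps_dP_df$, which takes values in $[-2,2]^k$.
  For each $i$ we have $\Lambda(f) = \EE_x f_i(x)G_i(x)$, and $G_i$ does not
  involve $f_i$. Thus $f_i(x)$ maximises $uG_i(x) - \kappa u^2/2$ over
  $u \in [-1,1]$, which means that
  \begin{equation}
    \label{eq:global}
    f = \cl(G/\kappa).
  \end{equation}

  For $y \in \ZZ_N$, define $F_y(x) = f(y + \phi(x))$. We show that, for some
  regular pair, $F_y$ is admissible for all but $o(N)$ values of $y$. Choose
  $(D',\phi)$ as in Step 2, with signs inherited from $D$, and choose $y$
  uniformly and independently. Fix $t < T$, $i \in [k]$ and
  $x \in \square_i(L_{t+1})$, and write $W = W_{t,i}(x)$. The point
  $y' = y + \phi(x)$ is independent of $(D',\phi)$. Let
  $\zeta(d) = \eps_d(P_df)_i(y')$ for $d \in D'$ and $\zeta(d) = 0$ otherwise,
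  and put
  \[
    X_{t,i,x} = \frac{1}{p_1|W|}\sum_{v \in W}\zeta(\phi(v)).
  \]
  When $(D',\phi)$ is regular, \eqref{eq:nowrap} gives
  \begin{equation}
    \label{eq:local}
    \big(w_t\,P^{(t)}F_y^{(t)}\big)_i(x)
    = \frac{p_1q_t^2}{|V_t|} \cdot \frac{X_{t,i,x}}{\kappa}.
  \end{equation}

  Let $\bar\zeta = \EE_{d \in \ZZ_N}\zeta(d)$. Given $y'$, the variable
  $\bar\zeta/p_1$ has mean $G_i(y')$ and variance at most $2/(p_1N)$. Now
  condition on $D'$ too. We have $\zeta(\phi(0)) = 0$. For non-zero $v \in W$,
  the variable $\zeta(\phi(v))$ has mean $\bar\zeta$ and second moment at most
  $|D'|/N$. If $v,v' \in W$ are not parallel, then $0 < |\det(v,v')| < N$, so
  $\phi(v)$ and $\phi(v')$ are independent. Grouping by the sup norm $m$ of the
  common primitive direction, the number of parallel pairs of non-zero vectors
  in $\Gamma_t$ is
  \[
    O\Big(\sum_{m \le q_t} m\,(q_t/m)^2\Big) = O(L_t^2\log N).
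  \]
  So $X_{t,i,x}$ has conditional mean $(1 + O(1/|W|))\bar\zeta/p_1$ and
  conditional variance $O\big(|D'|\log N/(Np_1^2L_t^2)\big)$. Since
  $\EE|D'| \le 2p_1N$ and $p_1L_t^2 \ge N^c$, we conclude that
  $\EE(X_{t,i,x} - G_i(y'))^2 = O(N^{-c}\log N)$. Consequently
  \[
    \Delta = \sum_{t < T} \frac{1}{q_t^2} \sum_{i=1}^k
    \sum_{x \in \square_i(L_{t+1})} \big(X_{t,i,x} - G_i(y + \phi(x))\big)^2
  \]
  has expectation $O(N^{-c}\log^2N)$.

  By \eqref{eq:typical}, we can fix a regular pair for which
  $\EE_y\Delta = O(N^{-c}\log^2N)$. Then $\Delta \le N^{-c/2}$ for all but
  $o(N)$ values of $y$. For these $y$, equations \eqref{eq:sizeV},
  \eqref{eq:global} and \eqref{eq:local} show that the left side of
  \eqref{eq:admissible} with $F = F_y$ is $O(N^{-c/4})$. Here we use that the
  $i$-th coordinates of both functions in \eqref{eq:admissible} vanish outside
  $\square_i(L_{t+1})$. Hence these $F_y$ are admissible.

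  \medskip
  \noindent\emph{Step 4: approximating $f$.}
  For each $y \in \ZZ_N$, let $h_y \in \cN_T$ be closest to $F_y^{(T)}$. The box
  $\square_1(L_T)$ is contained in every $\square_i(L_T)$, and has at least
  $L_T^2 \ge N/\log^2N$ points. By Step 3,
  \[
    \EE_{y \in \ZZ_N,\, z \in \square_1(L_T)}\, |h_y(z) - f(y + \phi(z))|^2
    \le (40k^3)^2\tau^2 + o(1).
  \]
  Lemma~\ref{lem:patch}, with $Z = \phi(\square_1(L_T))$, now gives
  $\tilde f \in \cF$ with $\|\tilde f - f\| \le 41k^3\tau$. Replacing one
  coordinate at a time and using $|D| \le 2pN$, we get
  $|\Lambda(\tilde f) - \Lambda(f)| \le 2k\|\tilde f - f\| \le \eta/2$. Together
  with \eqref{eq:nearmax}, this proves (b).
\end{proof}

\section{Proof of Lemma~\ref{lem:extend}}
\label{sec:extend}

Fix a $\xi$-system with $\xi < 1/k$. By \eqref{eq:uniform} and Parseval's
identity, every $\psi \colon \Gamma \to \RR$ satisfies
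\begin{equation}
  \label{eq:mixing}
  \big\|\EE_{v \in V}\,\psi(\cdot + jv) - \EE\psi\big\| \le \xi\|\psi\|
  \qquad \text{for } 0 < |j| < q.
\end{equation}
The derivative of $P$ at $g \in \cK(\Gamma)$ is the linear operator
$A_g = \EE_{v \in V}\,\eps_vA_{g,v}$ on functions $u \colon \Gamma \to \RR^k$,
where
\[
  (A_{g,v}u)_i(x) = \sum_{j \ne i} u_j\big(x + (j-i)v\big)
  \prod_{l \ne i,j} g_l\big(x + (l-i)v\big).
\]
The identity
\[
  \langle u', A_gu \rangle = \EE_{x \in \Gamma,\, v \in V}\, \eps_v
  \sum_{i \ne j} u'_i(x + iv)\,u_j(x + jv) \prod_{l \ne i,j} g_l(x + lv)
\]
shows that $A_g$ is self-adjoint, with operator norm at most $k$.

The key point is that $A_g$ has only boundedly many large eigenvalues, however
sparse $V$ is. General bounds of this type for signings of graphs were proved by
Anderson, Hopkins, Rajaraman and Steurer~\cite{AHRS}; see also~\cite{BHSV}. We
give a short direct proof, modelled on Grothendieck's argument that a closed
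subspace of $L^2[0,1]$ consisting of bounded functions has finite dimension.

\begin{lemma}
  \label{lem:derivative}
  Let $g,h \in \cK(\Gamma)$.
  \begin{enumerate}[(a)]
    \item $\|Ph - Pg - A_g(h - g)\| = O_k\big(\|h - g\|^2 + \sqrt\xi\big)$.
    \item If $\|u\| \le 1$ and $i \in [k]$, then $|(A_gu)_i| \le k + \psi$
      pointwise, for some $\psi \ge 0$ with $\|\psi\| \le k\xi$.
    \item Let $\sigma > 0$. If $\xi$ is sufficiently small in terms of $k$ and
      $\sigma$, then $A_g$ has at most $9k^3/\sigma^2$ eigenvalues of absolute
      value at least $\sigma$, counted with multiplicity.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (a), put $e = h - g$ and expand the product defining $(P_v(g+e))_i(x)$.
  There are $O_k(1)$ terms of degree at least two in $e$. Each is bounded by a
  constant times $|e_j(x + (j-i)v)\,e_l(x + (l-i)v)|$ for some $j \ne l$. By
  Jensen's inequality and \eqref{eq:mixing}, the average of this expression over
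  $v$ has squared norm at most
  \[
    \EE_{x,v}\, e_j(x)^2\,e_l\big(x + (l-j)v\big)^2 \le \|e\|^4 + 16\xi.
  \]

  For (b), note that
  $|(A_gu)_i(x)| \le \sum_{j \ne i}\EE_v|u_j(x + (j-i)v)|$. By
  \eqref{eq:mixing}, the $j$-th summand is within $\xi$ in norm of the constant
  $\EE|u_j| \le 1$.

  For (c), let $a = \lfloor 9k^3/\sigma^2 \rfloor + 1$ and $\xi \le 5^{-a}/2$.
  Suppose that $u^1,\dots,u^a$ are orthonormal eigenvectors whose eigenvalues
  have absolute value at least $\sigma$. Take a $\frac12$-net of the unit sphere
  of $\RR^a$ consisting of at most $5^a$ unit vectors $\theta$, and apply (b) to
  each $\sum_l\theta_lu^l$. For fixed $i$ this gives, pointwise,
  \[
    \Big(\sum_{l=1}^a (A_gu^l)_i^2\Big)^{1/2}
    \le 2\max_\theta\Big|\sum_{l=1}^a\theta_l(A_gu^l)_i\Big|
    \le 2k + 2\sum_\theta\psi_\theta,
  \]
  where $\|\psi_\theta\| \le k\xi$. The right side has norm at most $3k$.
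  Squaring and summing over $i$ gives $a\sigma^2 \le 9k^3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
  Assume $\xi \le \tau^4$. Let $\Pi$ be the orthogonal projection onto the span
  of the eigenvectors of $A_h$ whose eigenvalues have absolute value at least
  $\tau$. If $\|g - h\| \le \tau$, then $\|(1 - \Pi)A_h(g-h)\| \le \tau^2$, so
  Lemma~\ref{lem:derivative}(a) gives
  \[
    \|Pg - Ph - \Pi A_h(g-h)\| = O_k(\tau^2).
  \]
  The vector $\Pi A_h(g-h)$ lies in the ball of radius $k\tau$ in the range of
  $\Pi$. This space does not depend on $g$, and has dimension at most
  $9k^3/\tau^2$ by Lemma~\ref{lem:derivative}(c). The ball therefore has a
  $\tau^2$-net of size $O_{k,\tau}(1)$. Translating it by $Ph$ gives the
  required net.
\end{proof}

\section{Proof of Lemma~\ref{lem:compress}}
\label{sec:compress}

We will reconstruct $g$ from a small amount of data in $\Theta(\log q)$ rounds,
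each of which doubles the ratio of recovered values to stored values. Iterating
\eqref{eq:fixed} directly could multiply the error by a constant in each round.
This growth comes only from the eigenvectors of $A_g$ with large eigenvalues, so
we reconstruct those eigenvectors along with $g$ and use them to cancel it. The
device is similar in spirit to the recursive projection method of Shroff and
Keller~\cite{SK} in numerical analysis.

Put
\[
  \sigma = \frac{1}{8K}, \qquad a_0 = \lceil 9k^3/\sigma^2 \rceil, \qquad
  \nu = \frac{1}{2a_0 + 2}, \qquad U = \frac{k}{\sigma}.
\]
We choose $\beta > 0$ sufficiently small in terms of $k$, $K$ and $\tau$, then
$m \in \NN$ sufficiently large, and finally $\xi \le \beta^6$ sufficiently small
in terms of all of these. Until the final count, implied constants depend only
on $k$ and $K$. In an identity between functions, $O(\cdot)$ refers to the norm.

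Fix the $\xi$-system and $w$, let $g$ satisfy \eqref{eq:fixed}, and write
$A = A_g$. The interval $(\sigma,2\sigma)$ contains $a_0 + 1$ disjoint open
intervals of length $2\nu\sigma$. By Lemma~\ref{lem:derivative}(c), one of them
contains the absolute value of no eigenvalue of $A$. Let $\sigma_1$ be its right
endpoint. Every eigenvalue $\lambda$ then satisfies $|\lambda| \ge \sigma_1$ or
$|\lambda| \le (1-\nu)\sigma_1$. Let $\lambda_1,\dots,\lambda_a$ be those of the
first kind, where $0 \le a \le a_0$, and let $u^1,\dots,u^a$ be corresponding
orthonormal eigenvectors. As $u^l = Au^l/\lambda_l$,
Lemma~\ref{lem:derivative}(b) gives
\begin{equation}
  \label{eq:bounded}
  U\cl(u^l/U) = u^l + O(\xi).
\end{equation}

A \emph{state} is a tuple $H = (h^0,\dots,h^a)$ with $h^0 \in \cK(\Gamma)$ and
$h^l \colon \Gamma \to [-U,U]^k$ for $l \ge 1$. It is \emph{good} if
\[
  \|h^0 - g\| \le \beta^2 \qquad \text{and} \qquad
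  \|h^l - u^l\| \le \beta \quad (1 \le l \le a).
\]
Round all values of $g$ and of the $U\cl(u^l/U)$ towards zero to multiples of
$\beta^3$. By \eqref{eq:bounded}, the result is a good state, which we call
$H_*$.

For a state $H$ and $v \in V$, define
\[
  Q_vH = \eps_v\big(P_vh^0, A_{h^0,v}h^1, \dots, A_{h^0,v}h^a\big)
  \qquad \text{and} \qquad QH = \EE_{v \in V}\,Q_vH.
\]
The vector $Q_vH(x)$ has length $O(1)$, and depends on $H$ only through the
values $H(x + jv)$ with $0 < |j| < k$. Let $\cT$ be the finite set of matrices
$(\Theta_{lj})_{0 \le l,j \le a}$ whose entries are multiples of $\beta^3$ in
$[-2/\sigma, 2/\sigma]$. For $\Theta \in \cT$ and a tuple $Y = (y^0,\dots,y^a)$
of functions $\Gamma \to \RR^k$, put $\tilde y^l = \sum_j\Theta_{lj}y^j$ and
define the state
\[
  \Psi_\Theta(Y) = \big(\cl(w\tilde y^0),\, U\cl(\tilde y^1/U), \dots,
  U\cl(\tilde y^a/U)\big).
\]
Its value at $x$ is determined by $\Theta$, $w(x)$ and $Y(x)$.

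\begin{lemma}
  \label{lem:correct}
  For every good state $H$ there is $\Theta \in \cT$ such that $\Psi_\Theta(Y)$
  is good whenever $\|Y - QH\| \le \beta^3$.
\end{lemma}

\begin{proof}
  Write $e^0 = h^0 - g$ and $e^l = h^l - u^l$ for $l \ge 1$. Since $h^l$ is
  bounded, telescoping the products in the definition of $A_{h^0}$ gives
  $\|(A_{h^0} - A)h^l\| = O(\|e^0\|)$. Together with
  Lemma~\ref{lem:derivative}(a), this yields
  \[
    y^0 = Pg + Ae^0 + O(\beta^3), \qquad
    y^l = \lambda_lu^l + Ae^l + O(\beta^2) \quad (l \ge 1).
  \]
  In particular, $y^j = \lambda_ju^j + O(\beta)$ for $j \ge 1$.

  For $0 \le l \le a$ and $1 \le j \le a$, let
  $\theta_{lj} = \langle e^l,u^j \rangle$, so that $|\theta_{lj}| \le \|e^l\|$.
  By the choice of $\sigma_1$,
  \[
    Ae^l = \sum_{j=1}^a\theta_{lj}\lambda_ju^j + \omega^l,
    \qquad \text{where } \|\omega^l\| \le (1-\nu)\sigma_1\|e^l\|.
  \]
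  It follows that
  \begin{align*}
    y^0 - \sum_{j=1}^a\theta_{0j}y^j &= Pg + \omega^0 + O(\beta^3), \\
    \frac{1}{\lambda_l}\Big(y^l - \sum_{j=1}^a\theta_{lj}y^j\Big)
    &= u^l + \frac{\omega^l}{\lambda_l} + O(\beta^2) \qquad (l \ge 1).
  \end{align*}
  The coefficients of the $y^j$ on the left do not depend on $Y$, and have
  absolute value at most $2/\sigma$. Rounding them towards zero gives a matrix
  $\Theta \in \cT$, and changes each left side by $O(\beta^3)$. By
  \eqref{eq:fixed} and \eqref{eq:bounded}, and since $2K\sigma = 1/4$ and
  $\beta$ is small,
  \begin{align*}
    \|\cl(w\tilde y^0) - g\| &\le \xi + 2K\sigma\beta^2 + O(\beta^3)
    \le \beta^2, \\
    \|U\cl(\tilde y^l/U) - u^l\| &\le (1-\nu)\beta + O(\beta^2) \le \beta
    \qquad (l \ge 1). \qedhere
  \end{align*}
\end{proof}

The gain in each round comes from the following configuration. We write
$\mathbf e_1,\dots,\mathbf e_M$ for the standard basis of $\ZZ^M$.

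\begin{lemma}
  \label{lem:block}
  For every $m \in \NN$ there are $M,\ell,r \in \NN$ and sets $R \subset \ZZ^M$
  and $B \subset [\ell]^M$, with $|R| = r$ and $|B| = 4r$, satisfying the
  following. For each $b \in B$ there is $J(b) \subset [M]$ of size $m$ such
  that $b + j\mathbf e_i \in R$ whenever $i \in J(b)$ and $0 < |j| < k$.
\end{lemma}

\begin{proof}
  Let $R$ be a $\frac1{10}$-random subset of $\{1-k,\dots,\ell+k\}^M$. For fixed
  $b \in [\ell]^M$, each $i \in [M]$ has the required property independently
  with probability $10^{-(2k-2)}$. Let $B$ be the set of $b$ for which at least
  $m$ indices have it. Choose $M$ so large that $\PP(b \in B) \ge 1/2$, and then
  $\ell$ so large that $(\ell + 2k)^M \le \frac65\ell^M$. Then
  $\EE(|B| - 4|R|) > 0$, so some outcome has $|B| > 4|R|$. In that outcome $B$
  is non-empty, and hence so is $R$. Discard elements of $B$ until $|B| = 4|R|$.
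\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
  Fix the objects given by Lemma~\ref{lem:block}. They do not depend on $g$ or
  $\xi$, and we may assume that $q > \ell$ and $8r\xi \le 1/4$. Let $T$ be the
  largest integer with $(2r)^T \le q$. For $0 \le t \le T$ we construct sets
  $Z_t,I_t \subset \Gamma$, good states $H_{t,z}$ for $z \in Z_t$, and a list of
  choices called the \emph{record}, with these properties.
  \begin{enumerate}[(i)]
    \item $|Z_t| = (2r)^t$ and $|I_t| \le r^t$, and the record determines both
      sets.
    \item For $x \in \Gamma$ and $z \in Z_t$, the value $H_{t,z}(x+z)$ can be
      computed from $x$, $z$, the record and the restriction of $H_*$ to
      $x + I_t$. The computation uses the system and $w$, but no other
      information about $g$.
  \end{enumerate}
  To begin, record $a$ and set $Z_0 = I_0 = \{0\}$ and $H_{0,0} = H_*$.

  Suppose that stage $t < T$ is complete. For each $z \in Z_t$, let $\Theta_z$
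  be the matrix that Lemma~\ref{lem:correct} provides for $H_{t,z}$. Choose
  $v_1,\dots,v_M \in V$ independently and uniformly, and define
  $\pi \colon \ZZ^M \to \Gamma$ by $\pi(b) = \sum_ib_iv_i$. For
  $(z,b) \in Z_t \times B$, put
  \[
    Y_{z,b} = \frac1m\sum_{i \in J(b)}Q_{v_i}H_{t,z}.
  \]
  The summands are independent and bounded, with mean $QH_{t,z}$. Thus
  $\EE\|Y_{z,b} - QH_{t,z}\|^2 = O(1/m)$, which is at most $\beta^6/4$ by our
  choice of $m$. Call $(z,b)$ \emph{inaccurate} if
  $\|Y_{z,b} - QH_{t,z}\| > \beta^3$. The expected proportion of inaccurate
  pairs is at most $1/4$.

  Say that $(z,b)$ \emph{collides} if $z + \pi(b) \in Z_t + \pi(b')$ for some
  $b' \in B \setminus \{b\}$. Given $b \ne b'$, choose $i$ with $b_i \ne b'_i$
  and condition on all the directions except $v_i$. As $0 < |b_i - b'_i| < q$,
  we can apply \eqref{eq:mixing} to the indicator of a translate of $Z_t$,
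  obtaining
  \[
    \EE\,\big|\{z \in Z_t : z + \pi(b) - \pi(b') \in Z_t\}\big|
    \le \frac{|Z_t|^2}{q^2} + \xi|Z_t| \le 2\xi|Z_t|.
  \]
  Here we used $|Z_t| \le q$ and $q \ge 1/\xi$. The expected proportion of
  colliding pairs is therefore at most $2\xi|B| \le 1/4$.

  We can thus fix $v_1,\dots,v_M$ and retain exactly half of the pairs in
  $Z_t \times B$, in such a way that no retained pair is inaccurate or collides.
  Add the directions, the matrices $\Theta_z$ and the set of retained pairs to
  the record. Let $Z_{t+1}$ consist of the points $z + \pi(b)$ with $(z,b)$
  retained, which are distinct, and define
  \[
    I_{t+1} = I_t + \pi(R), \qquad
    H_{t+1,\,z+\pi(b)} = \Psi_{\Theta_z}(Y_{z,b}).
  \]
  The new states are good by Lemma~\ref{lem:correct}, and (i) holds. To check
  (ii), observe that the value of $H_{t+1,z+\pi(b)}$ at $x + z + \pi(b)$ is
  computed from the values of $H_{t,z}$ at
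  \[
    x + \pi(b + j\mathbf e_i) + z \qquad (i \in J(b),\ 0 < |j| < k).
  \]
  Each of these points has the form $x' + z$ with $x' \in x + \pi(R)$. By
  induction, computing $H_{t,z}(x' + z)$ requires $H_*$ only on
  $x' + I_t \subset x + I_{t+1}$. This completes the construction.

  Now apply Lemma~\ref{lem:patch} to $g$, with $Z = Z_T$, with $h(x,z)$ the
  zeroth component of $H_{T,z}(x+z)$, and with
  $s = \lceil \log(2k/\tau^2)\,q^2/|Z_T| \rceil$. As every $H_{T,z}$ is good, we
  obtain $x_1,\dots,x_s$ and $\tilde g \in \cK(\Gamma)$ with
  \[
    \|\tilde g - g\|^2 \le \beta^4 + \tau^2/2 \le \tau^2.
  \]
  By (ii), the function $\tilde g$ is determined by the record, the points
  $x_l$, and the values of $H_*$ on the sets $x_l + I_T$.

  It remains to count these data as $g$ varies. Implied constants may now depend
  on $\tau$ as well. The number of records is at most
  \[
    \exp\Big(O\Big(T\log q + \sum_{t < T}|Z_t|\Big)\Big) = \exp(O(q)).
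  \]
  Since $|Z_T| > q/(2r)$, we have $s = O(q)$, and so there are
  $\exp(O(q\log q))$ choices for the $x_l$. Put
  $c_1 = \log 2/\log(2r) \in (0,1]$, so that $2^T \ge q^{c_1}/2$. The sets
  $x_l + I_T$ have total size at most
  \[
    sr^T = O(q^22^{-T}) = O(q^{2-c_1}),
  \]
  and there are $O(1)$ possibilities for each value of $H_*$. The number of
  possible functions $\tilde g$ is therefore
  $\exp\big(O(q\log q + q^{2-c_1})\big)$. With $c_0 = c_1/3$, this is at most
  $\exp(|\Gamma|^{1-c_0})$ once $q \ge 1/\xi$ is large enough.
\end{proof}

\subsection*{AI use}

The proofs and the text of this paper were produced by an AI system, Claude.

\end{document}
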